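\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,theorem}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{ethm}{Theorem}[section]
\newtheorem{eprop}[ethm]{Proposition}
\newtheorem{elem}[ethm]{Lemma}
\newtheorem{erem}[ethm]{Remark}
\newenvironment{eproof}[1][Proof]{\noindent{\emph{\textbf{#1}}}\\ $\lhd$~}{~$\rhd$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Optimal distortion of the Heisenberg group in manifolds\\ with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the least distortion with which the ball of radius $r$ of the discrete Heisenberg group embeds in a complete $N$-dimensional manifold with non-negative Ricci curvature is of order $(1+\frac{\log r}{N})^{1/4}$. The constants are universal, for all $r\geq2$ and $N\geq22$. The lower bound holds under the curvature-dimension condition $CD(0,N)$. It is derived from a dimension-free square function estimate for the Wasserstein distance between heat kernel measures.
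\end{abstract}

\section{Introduction}

On a complete manifold with non-negative Ricci curvature, the heat semigroup $(P_t)$ does not increase the Wasserstein distance $W_2$, and this property characterizes the sign of the curvature~\cite{vRS}. The dimension can be read on the heat flow as well. If it is at most $N$, then for all probability measures $\nu,\nu'$,
\begin{equation}\label{eq-twotimes}
W_2^2(P_s\nu,P_t\nu')\leq W_2^2(\nu,\nu')+2N(\sqrt s-\sqrt t)^2,\qquad s,t\geq0,
\end{equation}
see~\cite{kuwada,EKS}. Gentil~\cite{gentil} found a dimensional improvement at equal times, and inequalities of both kinds are equivalent to the curvature-dimension condition $CD(0,N)$, see~\cite{EKS,BGGK}.

\medskip

All these statements involve a measure and a semigroup. We ask here what the parameter $N$ says about the distance alone: which finite metric spaces can be found, up to a given distortion, inside a space satisfying $CD(0,N)$? Recall that an injective map $F$ has distortion $\mathrm{Lip}(F)\,\mathrm{Lip}(F^{-1})$.

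The classical restriction is the Bishop-Gromov inequality, and the natural test for going beyond it is the Heisenberg group. The ball $B_r$ of the discrete Heisenberg group has about $r^4$ points, so that volume comparison gives no obstruction once $N\geq4$. The continuous group even has the measure contraction property $MCP(0,5)$. It satisfies no curvature-dimension condition~\cite{juillet}, but this does not prevent it from lying inside a larger space which does. For other targets the following is known.
\begin{itemize}
\item In Hilbert space the least distortion of $B_r$ is of order $(\log r)^{1/2}$, by~\cite{assouad} and by Austin, Naor and Tessera~\cite{ANT}. Lafforgue and Naor~\cite{LN} treated uniformly convex spaces through \emph{vertical versus horizontal} inequalities.
\item In $L^1$ it is of order $(\log r)^{1/4}$, by Naor and Young~\cite{NY}.
\item Under a sign condition on the \emph{sectional} curvature it is unbounded, by Pauls~\cite{pauls}. Quantitative versions are due to Li~\cite{li}.
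\end{itemize}
These results rest on a linear structure or on triangle comparison. Neither is available under a bound on the Ricci curvature.

Our main result answers the question for $B_r$, in both parameters. Let $\mathsf c_N(r)$ be the infimum of the distortions of the maps from $B_r$ to complete $N$-dimensional manifolds with $\Ric\geq0$. Then, with universal constants $c,C>0$,
$$
c\Big(1+\frac{\log r}{N}\Big)^{1/4}\leq \mathsf c_N(r)\leq C\Big(1+\frac{\log r}{N}\Big)^{1/4},\qquad r\geq2,\ N\geq22.
$$
In a fixed dimension, the distortion is therefore unbounded, but it is only the square root of what Hilbert space requires. A bounded distortion can be reached if and only if $N$ is at least of order $\log r$.

\medskip

For the lower bound we replace a point $x$ by the function $\log p_t(x,\cdot)$, where $p_t$ is the heat kernel. In $\R^n$ this function is affine in $x$, up to an additive constant. We show that on a manifold the defect of affinity is controlled by the decrease of a relative entropy, with constants independent of the dimension. These decreases telescope over the scales, as in other forms of quantitative differentiation~\cite{LN,li}. The outcome is that the heat flow contracts the images of vertical pairs of the group much more than~\cite{vRS} predicts. The dimension is used once, at the very end, through~\eqref{eq-twotimes}. For the upper bound we use the metrics of Wei~\cite{wei}, whose orbits were studied by Pan and Wei~\cite{PW} and Pan~\cite{pan}. The new point there is the choice of the parameters in terms of $r$ and $N$.

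\bigskip

Section~\ref{sec-setting} gathers the tools and states the results. The dimension-free estimate is obtained in Section~\ref{sec-free}, and the main theorems are proved in Section~\ref{sec-proof}.

\medskip

We work with smooth weighted manifolds. The threshold $22$ concerns only the upper bound and has not been optimized. We do not determine the optimal distortion for nilpotent groups of higher step.

\section{Framework and main result}\label{sec-setting}

\subsection{Analytic tools}

\noindent{\bf Conventions.} The letters $c,C$ denote positive universal constants, and $C_A$ a constant depending only on $A$. They may change from line to line. Let $(M,g)$ be a smooth, complete, connected manifold of dimension $n$ without boundary, $d$ its distance, $\Psi$ a smooth function and $L=\Delta-\nabla\Psi\cdot\nabla$. For $N\in[n,\infty]$, the condition $CD(0,N)$ reads
$$
\Ric+\mathrm{Hess}\,\Psi\geq\frac{1}{N-n}\nabla\Psi\otimes\nabla\Psi ,
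$$
with $\Psi=0$ if $N=n$. It is invariant under scaling of $g$ and implies $CD(0,\infty)$, which is assumed throughout.

\medskip

\noindent{\bf Heat kernel measures.} Let $P_t=e^{tL}$, let $p_t>0$ be its kernel with respect to $e^{-\Psi}dx$, and let $\mu_x^t$ be the probability measure with density $p_t(x,\cdot)$. We write $H(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu$ and
$$
u_x^t=\log p_t(x,\cdot),\qquad H_t(x|y)=H(\mu_x^t|\mu_y^t).
$$
The following consequences of $CD(0,\infty)$ can be found in~\cite[Chap.~5 and~9]{BGL}. First, $W_2(\mu_x^t,\mu_y^t)\leq d(x,y)$. Next, $\mu=\mu_x^t$ satisfies the logarithmic Sobolev inequality
\begin{equation}\label{eq-lsi}
\mathrm{Ent}_\mu(e^u):=\int ue^ud\mu-\int e^ud\mu\,\log\int e^ud\mu\leq t\int|\nabla u|^2e^ud\mu .
\end{equation}
Consequently $\|f\|_{L^6(\mu)}\leq C\sqrt t$ for every $1$-Lipschitz $f$ with mean zero, and by~\cite{OV}
\begin{equation}\label{eq-tal}
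W_2^2(\nu,\mu_x^t)\leq4t\,H(\nu|\mu_x^t)
\end{equation}
for every probability measure $\nu$. Finally, Wang's Harnack inequality~\cite{wang} and its logarithmic form state that, for $q\geq1$ and bounded $\phi$,
\begin{equation}\label{eq-harnack}
\int\Big(\frac{d\mu_x^t}{d\mu_y^t}\Big)^qd\mu_y^t\leq e^{q(q-1)d(x,y)^2/4t},\qquad
P_t\phi(x)\leq\log P_t(e^\phi)(y)+\frac{d(x,y)^2}{4t}.
\end{equation}
The second inequality means that $H_t(x|y)\leq d(x,y)^2/4t$. The first one bounds the integrals of $e^{\pm(u_x^t-u_y^t)}$ against $\mu_x^t$, and hence
\begin{equation}\label{eq-moments}
\int|u_x^t-u_y^t|^{14}\,d\mu_x^t\leq C_A\qquad\text{if }d(x,y)\leq A\sqrt t .
\end{equation}
Functions will be measured, modulo constants, with the seminorm
$$
\|w\|_{x,t}=\Big\|w-\int w\,d\mu_x^t\Big\|_{L^{3/2}(\mu_x^t)} .
$$

\noindent{\bf The role of the dimension.} Under $CD(0,N)$ with $N<\infty$, inequality~\eqref{eq-twotimes} with $s=0$ and $\nu=\nu'=\delta_x$ gives
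\begin{equation}\label{eq-dim}
W_2^2(\delta_x,\mu_x^t)\leq2Nt .
\end{equation}

\subsection{The Heisenberg group}

The real Heisenberg group is $\R^2\times\R$ with the law $(v,s)(v',s')=(v+v',s+s'+\frac12\det(v,v'))$. Let $\HH$ be the subgroup generated by $a=((1,0),0)$ and $b=((0,1),0)$. The element $z=(0,1)$ is central and $a^mb^n=z^{mn}b^na^m$. We denote by $|\gamma|$ the word length with respect to $S=\{a^{\pm1},b^{\pm1}\}$, and by $B_r$ the ball $\{|\gamma|\leq r\}$ with the distance $|\gamma^{-1}\gamma'|$. It is classical that $|(v,s)|$ is comparable to $|v|+\sqrt{|s|}$. Moreover $|z^{h^2}|\leq4h$ for integers $h\geq1$, and $\sqrt s\leq|z^s|\leq5\sqrt s$ when $s$ is a power of $2$.

Let $Q_r=\{(v,s)\in\HH:\ |v|_\infty\leq c_0r,\ |s|\leq(c_0r)^2\}$, where the universal constant $c_0$ is such that $Q_r\subset B_{r/2}$. The symbol $\E$ denotes the average over $\gamma\in Q_r$. Right multiplication by a generator changes at most a proportion $C/r$ of $Q_r$. Therefore, for $k\in\HH$ and $\Phi:Q_r\cup Q_rk\to[0,A]$,
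\begin{equation}\label{eq-folner}
|\E\,\Phi(\gamma k)-\E\,\Phi(\gamma)|\leq CA\,|k|/r .
\end{equation}

\subsection{Main result}

\begin{ethm}[Optimal distortion]\label{theo-main}
Let $r\geq2$.
\begin{enumerate}
\item[(i)] If $M$ satisfies $CD(0,N)$ with $N<\infty$, every embedding of $B_r$ in $M$ has distortion at least $c\,(1+\frac{\log r}{N})^{1/4}$.
\item[(ii)] For every integer $N\geq22$ there is a complete metric with $\Ric>0$ on $\R^N$ in which $B_r$ embeds with distortion at most $C\,(1+\frac{\log r}{N})^{1/4}$.
\end{enumerate}
\end{ethm}

Part (i) comes from an inequality valid for all Lipschitz maps.

\begin{ethm}[Dimensional vertical versus horizontal inequality]\label{theo-vvh}
Assume $CD(0,N)$ with $N<\infty$. Let $r\geq2$, let $F:B_r\to M$ be $1$-Lipschitz and set $\eta(s)=\E\,d(F(\gamma),F(\gamma z^s))$. Then
\begin{equation}\label{eq-vvh}
\sum_{s\in\{1,2,4,\dots\},\ s\leq cr^2}\Big(\frac{\eta(s)}{\sqrt s}\Big)^4\leq CN .
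\end{equation}
\end{ethm}

\begin{erem}
Inequality~\eqref{eq-vvh} is sharp in two ways. Apply it to the maps of Theorem~\ref{theo-main}(ii), after scaling. Taking $r=e^N$ shows that the right-hand side must be of order $N$. Letting $r\to\infty$ with $N\geq22$ fixed shows that the exponent $4$ cannot be lowered, even with a constant depending on $N$. For Hilbert targets the corresponding exponent is $2$, see~\cite{ANT,LN}.
\end{erem}

\section{A dimension-free estimate for the heat kernel}\label{sec-free}

Only $CD(0,\infty)$ is used in this section. The next proposition says that differences of the functions $u_x^t$ behave as in Euclidean space, up to entropy defects.

\begin{eprop}[Linearization by the heat kernel]\label{prop-lin}
Let $t>0$, $1<\lambda\leq A$, and let $o,x,y,y'\in M$ be at mutual distances at most $A\sqrt t$. Then
\begin{align}
\big\|u_y^t+u_{y'}^t-2u_x^t\big\|_{o,t}^2&\leq C_A\big[H_t(x|y)+H_t(x|y')-H_{2t}(y|y')\big],\label{eq-space}\\
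\big\|u_x^t-u_y^t-\lambda P_{(\lambda-1)t}(u_x^{\lambda t}-u_y^{\lambda t})\big\|_{o,t}^2&\leq C_A\big[H_t(x|y)-\lambda H_{\lambda t}(x|y)\big].\label{eq-time}
\end{align}
In particular both brackets are non-negative for all points, all $t>0$ and all $\lambda>1$.
\end{eprop}

In $\R^n$ the first bracket equals $|y+y'-2x|^2/8t$ and the second one vanishes. We need three lemmas. The first two are limiting forms of the local hypercontractivity of heat kernel measures and of its reverse (see~\cite{BBG,BGL}). We include the short proofs.

\begin{elem}\label{lem-hyper}
Let $\lambda>1$ and $T=\lambda t$. If $\phi$ and $e^\phi$ belong to $L^1(\mu_x^T)$, then
\begin{equation}\label{eq-hyper}
\int e^{\lambda P_{T-t}\phi}\,d\mu_x^t\leq\Big(\int e^\phi\,d\mu_x^T\Big)^\lambda .
\end{equation}
Moreover, for $\phi\in L^{3/2}(\mu_x^T)$,
\begin{equation}\label{eq-decay}
\|P_{T-t}\phi\|_{x,t}\leq(2/\lambda)^{1/3}\,\|\phi\|_{x,T}.
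\end{equation}
\end{elem}

\begin{eproof}
Let first $\phi$ be smooth with compact support. For $s\in[t,T]$ put $u=\frac TsP_{T-s}\phi$ and $\Lambda(s)=s\log\int e^ud\mu_x^s$. As $\partial_su=-Lu-u/s$, we get from~\eqref{eq-lsi}
$$
\Lambda'(s)\int e^ud\mu_x^s=s\int|\nabla u|^2e^ud\mu_x^s-\mathrm{Ent}_{\mu_x^s}(e^u)\geq0 .
$$
The inequality $\Lambda(t)\leq\Lambda(T)$ is~\eqref{eq-hyper}. It extends to bounded $\phi$ by approximation, and to general $\phi$ by truncation and Fatou's lemma.

Applying~\eqref{eq-hyper} to $\eps\phi$ and expanding as $\eps\to0$ gives $\lambda\,\mathrm{Var}_{\mu_x^t}(P_{T-t}\phi)\leq\mathrm{Var}_{\mu_x^T}(\phi)$. The operator $\phi\mapsto P_{T-t}\phi-\int\phi\,d\mu_x^T$ thus has norm at most $\lambda^{-1/2}$ from $L^2(\mu_x^T)$ to $L^2(\mu_x^t)$. Between the $L^1$ spaces its norm is at most $2$. The Riesz-Thorin theorem yields~\eqref{eq-decay}.
\end{eproof}

\begin{elem}\label{lem-bhat}
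For all $y,y'\in M$,
$$
H_{2t}(y|y')\leq-2\log\int\sqrt{p_t(y,\cdot)\,p_t(y',\cdot)}\;e^{-\Psi}dx .
$$
\end{elem}

\begin{eproof}
Let $\nu$ be the probability measure with density proportional to $\sqrt{p_t(y,\cdot)p_t(y',\cdot)}$. The right-hand side equals $H(\nu|\mu_y^t)+H(\nu|\mu_{y'}^t)$. For bounded $\phi$, integrate the second inequality of~\eqref{eq-harnack} against an optimal coupling of $\mu_y^t$ and $\nu$. With~\eqref{eq-tal} and the variational formula for the entropy,
$$
\int\phi\,d\mu_y^{2t}\leq\int\log P_t(e^\phi)\,d\nu+\frac{W_2^2(\mu_y^t,\nu)}{4t}
\leq\log\int e^\phi d\mu_{y'}^{2t}+H(\nu|\mu_{y'}^t)+H(\nu|\mu_y^t).
$$
It remains to take the supremum over $\phi$.
\end{eproof}

\begin{elem}\label{lem-jensen}
Let $w$ satisfy $\int|w|^{14}d\mu_x^t\leq A$ and $J:=\log\int e^wd\mu_x^t-\int w\,d\mu_x^t\leq A$. If $d(o,x)\leq A\sqrt t$, then $\|w\|_{o,t}^2\leq C_AJ$.
\end{elem}

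\begin{eproof}
Write $\mu=\mu_x^t$. Changing $A$, we may assume that $\int w\,d\mu=0$. Since $e^w-1-w\geq c\min(w^2,|w|)$, we have $\int\min(w^2,|w|)\,d\mu\leq C(e^J-1)\leq C_AJ$. By H\"older's inequality,
$$
\int|w|^{7/4}d\mu\leq\Big(\int_{|w|\leq1}w^2d\mu\Big)^{7/8}+\Big(\int|w|^{14}d\mu\Big)^{1/8}\mu(|w|>1)^{7/8}\leq C_AJ^{7/8}.
$$
By~\eqref{eq-harnack}, $d\mu_o^t/d\mu$ has norm at most $C_A$ in $L^7(\mu)$. H\"older's inequality once more gives $\|w\|_{L^{3/2}(\mu_o^t)}\leq C_A\|w\|_{L^{7/4}(\mu)}\leq C_A\sqrt J$.
\end{eproof}

\begin{eproof}[Proof of Proposition~\ref{prop-lin}]
In both cases we apply Lemma~\ref{lem-jensen}. The moment assumption follows from~\eqref{eq-moments}, together with Jensen's inequality for $P_{(\lambda-1)t}$ in the second case. Both brackets are at most $C_A$.

For~\eqref{eq-space} take $w=\frac12(u_y^t+u_{y'}^t)-u_x^t$. Then $-2\int w\,d\mu_x^t=H_t(x|y)+H_t(x|y')$, and $2\log\int e^wd\mu_x^t\leq-H_{2t}(y|y')$ by Lemma~\ref{lem-bhat}. So $2J$ is at most the bracket.

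For~\eqref{eq-time} let $T=\lambda t$, $\phi=u_x^T-u_y^T$ and $w=\lambda P_{T-t}\phi-(u_x^t-u_y^t)$. Then $-\int w\,d\mu_x^t$ equals the bracket, while by~\eqref{eq-hyper} at the point $y$,
$$
\int e^wd\mu_x^t=\int e^{\lambda P_{T-t}\phi}d\mu_y^t\leq\Big(\int e^\phi d\mu_y^T\Big)^\lambda=1 .
$$
So $J$ is again at most the bracket.
\end{eproof}

The seminorm controls the Wasserstein distance $W_1$.

\begin{elem}\label{lem-w1}
If $d(x,y)\leq A\sqrt t$, then $W_1(\mu_x^t,\mu_y^t)\leq C_A\sqrt t\;\|u_y^t-u_x^t\|_{x,t}$.
\end{elem}

\begin{eproof}
Let $w=u_y^t-u_x^t$ and $m=\int w\,d\mu_x^t\leq0$. If $f$ is $1$-Lipschitz and $\int f\,d\mu_x^t=0$, then
$$
\int f\,d\mu_y^t=\int f\,(e^w-e^m)\,d\mu_x^t\leq\int|w-m|\,|f|\,(1+e^w)\,d\mu_x^t .
$$
Apply H\"older's inequality with exponents $3/2$, $6$, $6$, then~\eqref{eq-harnack} and Kantorovich duality.
\end{eproof}

We turn to the group. The next lemma expresses that a function on $\HH$ which is affine in the directions $a$ and $b$ is polynomial in the direction $z$. For Lie groups, results of this kind are in~\cite{ALD}.

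\begin{elem}\label{lem-alg}
Let $I$ be the left ideal of the group algebra $\R[\HH]$ generated by $a+a^{-1}-2$ and $b+b^{-1}-2$. There is a universal constant $C_0$ such that, for all integers $\lambda\geq7$ and $1\leq n\leq7$,
\begin{equation}\label{eq-alg}
z^n-1-\sum_{l=1}^7c_{n,l}\,(z^{\lambda l}-1)\in I
\end{equation}
for some real numbers $c_{n,l}$ with $\sum_l|c_{n,l}|\leq C_0/\lambda$.
\end{elem}

\begin{eproof}
We first show that $(z-1)^8\in I$. Since $b^{n+1}-2b^n+b^{n-1}\in I$, we have $b^n\equiv1+n(b-1)$ modulo $I$. Also $b^n(a+a^{-1}-2)=(z^{-n}a+z^na^{-1}-2)\,b^n$ belongs to $I$. Hence
$$
\theta_n:=(z^{-n}a+z^na^{-1}-2)\big(1+n(b-1)\big)\in I,\qquad n\in\Z .
$$
Let $\pi(X)=(X-z)^2(X-z^{-1})^2=\sum_{n=0}^4\pi_nX^n$. Its coefficients are central, and $z^{\pm1}$ are double roots. The terms containing $a^{\pm1}$ therefore cancel in $\sum\pi_n\theta_n$ and in $\sum\pi_n\theta_{n+1}$. These two sums give
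$$
\pi(1)+\pi'(1)(b-1)\in I,\qquad\pi(1)+\big(\pi'(1)+\pi(1)\big)(b-1)\in I .
$$
By subtraction $\pi(1)(b-1)\in I$. Multiplying the first relation by $\pi(1)$, we obtain $\pi(1)^2\in I$. As $\pi(1)=z^{-2}(z-1)^4$, the claim follows.

Thus $z^n\equiv\sum_{i\leq7}\binom ni(z-1)^i$ for $n\geq0$, which is a polynomial in $n$ of degree at most $7$. Interpolate it at $0,\lambda,\dots,7\lambda$. This gives~\eqref{eq-alg} with $c_{n,l}=\ell_l(n/\lambda)$, where $\ell_0,\dots,\ell_7$ are the Lagrange polynomials of the nodes $0,\dots,7$. The bound holds because $\ell_l(0)=0$ for $l\geq1$.
\end{eproof}

We fix once and for all a power of two $K\geq4$ such that $\lambda=K^2$ satisfies $C_0(2/\lambda)^{1/3}\leq1/2$. We can now state the key estimate.

\begin{ethm}[Square function estimate]\label{thm-square}
Assume $CD(0,\infty)$. Let $r\geq2$ and let $F:B_r\to M$ be $1$-Lipschitz. For $j\geq0$ and $h=K^j$ set
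$$
\omega_j(\gamma)=\frac1h\,W_1\Big(\mu_{F(\gamma)}^{h^2},\,\mu_{F(\gamma z^{h^2})}^{h^2}\Big).
$$
Then, for a universal constant $c_1>0$,
$$
\sum_{j\geq0,\ K^j\leq c_1r}\E\,\omega_j^2\leq C .
$$
\end{ethm}

Note that the contraction of $W_2$ gives only $\omega_j\leq4$ for each $j$.

\medskip

\begin{eproof}
Let $j_*$ be the largest index in the sum, assumed non-empty. Every group element below is of the form $\gamma k$ with $\gamma\in Q_r$ and $|k|\leq CK^{j_*}$, so it lies in $B_r$ if $c_1$ is small enough. We abbreviate $u^t(\gamma)=u^t_{F(\gamma)}$ and $H_t(\gamma|\gamma')=H_t(F(\gamma)|F(\gamma'))$.

\medskip

\noindent{\bf The defects are summable.} For an integer $h\geq1$ and $t>0$ let
$$
\kappa(h,t)=\frac t{h^2}\sum_{\tau\in S}\E\,H_t(\gamma|\gamma\tau^h)\in[0,1].
$$
By~\eqref{eq-time}, $\kappa$ is non-increasing in $t$. By~\eqref{eq-folner},
\begin{multline}\label{eq-mean}
\sum_{\tau\in S}\E\big[H_t(\gamma|\gamma\tau^{-h})+H_t(\gamma|\gamma\tau^h)-H_{2t}(\gamma\tau^{-h}|\gamma\tau^h)\big]\\
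=\frac{2h^2}t\big(\kappa(h,t)-\kappa(2h,2t)+O(h/r)\big).
\end{multline}
The left-hand side is non-negative by~\eqref{eq-space}, so $\kappa(2h,2t)\leq\kappa(h,t)+Ch/r$ for every $t>0$.

From now on $h=K^j$, $t=h^2$ and $\kappa_j=\kappa(h,t)$. Iterating the two monotonicity properties, we see that $\kappa_{j+2}=\kappa(K^2h,K^4t)$ satisfies
$$
\kappa_{j+2}\leq\min\big(\kappa(2h,2t),\,\kappa(h,\lambda t)\big)+Ch/r .
$$
Define $\mathcal D_j(\gamma)\in[0,C]$ as the sum over $\tau\in S$ of the bracket in~\eqref{eq-mean} and of the quantity $H_t(\gamma|\gamma\tau^h)-\lambda H_{\lambda t}(\gamma|\gamma\tau^h)$. The latter contributes $\kappa(h,t)-\kappa(h,\lambda t)$ to the average. Hence $\E\,\mathcal D_j\leq3(\kappa_j-\kappa_{j+2})+CK^j/r$, and
\begin{equation}\label{eq-carleson}
\sum_{j\leq j_*}\E\,\mathcal D_j\leq C .
\end{equation}

\noindent{\bf Passing from one scale to the next.} Set
$$
\nu_j(\gamma)=\max_{1\leq n\leq7}\big\|u^t(\gamma z^{nh^2})-u^t(\gamma)\big\|_{F(\gamma),t}\,.
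$$
We have $\nu_j\leq C$ by~\eqref{eq-moments}, and $\omega_j\leq C\nu_j$ by Lemma~\ref{lem-w1}.

Write each of the seven elements~\eqref{eq-alg} as a finite linear combination of terms $k(\tau+\tau^{-1}-2)$, with $k\in\HH$ and $\tau\in S$. Choose also a word in $S$ for each $z^{\lambda l}$, $1\leq l\leq7$. Let $\mathcal K\subset\HH$ be the finite set formed by these elements $k$ and by all the prefixes of these words. These choices are universal. Let $\Theta_h$ be the endomorphism of $\HH$ sending $a,b,z$ to $a^h,b^h,z^{h^2}$, so that $|\Theta_hk|\leq h|k|$, and put
$$
\eps_j(\gamma)^2=\sum_{k\in\mathcal K}\mathcal D_j(\gamma\,\Theta_hk).
$$
By~\eqref{eq-folner} and~\eqref{eq-carleson}, $\sum_{j\leq j_*}\E\,\eps_j^2\leq C$.

Extend the map $k\mapsto u^t(\gamma\,\Theta_hk)$ linearly and apply it to~\eqref{eq-alg}. Each term $k(\tau+\tau^{-1}-2)$ becomes a second difference of $u^t$, which is estimated by~\eqref{eq-space} with $o=F(\gamma)$. Therefore
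\begin{equation}\label{eq-step1}
\nu_j(\gamma)\leq\frac{C_0}\lambda\max_{1\leq l\leq7}\big\|u^t(\gamma z^{\lambda lh^2})-u^t(\gamma)\big\|_{F(\gamma),t}+C\eps_j(\gamma).
\end{equation}
Next, follow the word chosen for $z^{\lambda l}$, each letter $\tau$ being replaced by $\tau^h$, and add up the inequalities~\eqref{eq-time} for its steps. We obtain
$$
\Big\|u^t(\gamma z^{\lambda lh^2})-u^t(\gamma)-\lambda P_{(\lambda-1)t}\big(u^{\lambda t}(\gamma z^{\lambda lh^2})-u^{\lambda t}(\gamma)\big)\Big\|_{F(\gamma),t}\leq C\eps_j(\gamma).
$$
Now $\lambda t=\lambda h^2=K^{2(j+1)}$, so the function to which $P_{(\lambda-1)t}$ is applied is one of those defining $\nu_{j+1}(\gamma)$. By~\eqref{eq-decay}, the maximum in~\eqref{eq-step1} is at most $\lambda(2/\lambda)^{1/3}\nu_{j+1}(\gamma)+C\eps_j(\gamma)$. With our choice of $\lambda$,
$$
\nu_j\leq\tfrac12\,\nu_{j+1}+C\eps_j,\qquad0\leq j\leq j_* .
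$$
Since $\nu_{j_*+1}\leq C$, Minkowski's inequality gives
$$
\Big(\sum_{j\leq j_*}\E\,\nu_j^2\Big)^{1/2}\leq\frac12\Big(\sum_{j\leq j_*}\E\,\nu_j^2\Big)^{1/2}+C ,
$$
and the theorem follows.
\end{eproof}

\section{Proof of Theorems~\ref{theo-main} and~\ref{theo-vvh}}\label{sec-proof}

\noindent$\lhd$~{\bf The dimensional inequality.} Let $s\leq cr^2$ be a power of two, with $c\leq c_1^2$ small enough for all the elements below to lie in $B_r$. Let $h=K^j\leq\sqrt s$, so that $h^2$ divides $s$. We go from $F(\gamma)$ to $F(\gamma z^s)$ through the measures $\mu^{h^2}_{F(\gamma z^{ih^2})}$. By~\eqref{eq-dim} and the triangle inequality for $W_1$,
$$
d\big(F(\gamma),F(\gamma z^s)\big)\leq2\sqrt{2N}\,h+h\sum_{0\leq i<s/h^2}\omega_j(\gamma z^{ih^2}).
$$
As $\omega_j\leq4$, averaging and using~\eqref{eq-folner} leads to
\begin{equation}\label{eq-tradeoff}
\eta(s)\leq2\sqrt{2N}\,h+\frac sh\Big(\E\,\omega_j+C\frac{\sqrt s}r\Big).
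\end{equation}

Suppose that $\eta(s)\geq4\sqrt{2N}$, and let $j=j(s)\geq0$ be defined by
$$
4\sqrt{2N}\,K^j\leq\eta(s)<4\sqrt{2N}\,K^{j+1}.
$$
Since $\eta(s)\leq5\sqrt s$ and $4\sqrt2>5$, we have $K^j\leq\sqrt s\leq c_1r$. The first term on the right of~\eqref{eq-tradeoff} is at most $\eta(s)/2$, and $\eta(s)\leq C\sqrt N\,h$. Hence
$$
\frac{\eta(s)^4}{s^2}\leq CN\Big(\E\,\omega_j^2+\frac s{r^2}\Big).
$$
For each value $j$ taken by $j(s)$, let $s_j$ be the smallest $s$ with $j(s)=j$. Every other such $s$ satisfies $\eta(s)\leq K\eta(s_j)$, so together they contribute at most $2K^4\eta(s_j)^4/s_j^2$ to~\eqref{eq-vvh}. The $s_j$ are distinct powers of two, at most $cr^2$. By Theorem~\ref{thm-square}, the total contribution is at most
$$
CN\sum_j\Big(\E\,\omega_j^2+\frac{s_j}{r^2}\Big)\leq CN .
$$
For the remaining $s$ we have $\eta(s)^4/s^2\leq C\min(1,N^2/s^2)$, and the sum of these terms is at most $C(1+\log N)$. This proves Theorem~\ref{theo-vvh}.

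\medskip

\noindent{\bf The lower bound.} Let $F:B_r\to M$ have distortion $D\geq1$. After scaling $g$, we may assume that $F$ is $1$-Lipschitz and that $F^{-1}$ is $D$-Lipschitz. Then $\eta(s)\geq\sqrt s/D$, and~\eqref{eq-vvh} gives $\log(cr^2)\leq CND^4$. Together with $D\geq1$, this is Theorem~\ref{theo-main}(i).

\medskip

\noindent{\bf The upper bound: curvature.} Let $q=N-4\geq18$, and let $0<\alpha\leq1/4$, $\beta=1+2\alpha$ and $\eps>0$ with $\eps^2\leq\alpha q/2$. We identify $\R^N$ with the product of $\R^{q+1}$ and of the real Heisenberg group. Denote by $\rho$ the radius in $\R^{q+1}$ and by $(x,y,s)$ the coordinates of the group. The form $\vartheta=ds-\frac12(x\,dy-y\,dx)$ is left-invariant. Following~\cite{wei}, we set
$$
g=d\rho^2+f_0^2\,g_{\mathbb S^q}+f_1^2\,(dx^2+dy^2)+f_2^2\,\vartheta^2,
$$
where, with $U=1+\rho^2$,
$$
f_0=\rho\,U^{-1/4},\qquad f_1=U^{-\alpha/2},\qquad f_2=\eps\,U^{-\beta/2}.
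$$
This metric is smooth and complete, and left translations of the group are isometries. So are $O(q+1)$ and the maps $(x,y,s)\mapsto(-x,-y,s)$ and $(x,y,s)\mapsto(x,-y,-s)$. By these symmetries and the rotations of the $(x,y)$-plane, the Ricci tensor is diagonal. Its eigenvalues in the radial, spherical, horizontal and vertical directions are
\begin{align*}
R_\rho&=-q\frac{f_0''}{f_0}-2\frac{f_1''}{f_1}-\frac{f_2''}{f_2},\\
R_0&=(q-1)\frac{1-f_0'^2}{f_0^2}-\frac{f_0''}{f_0}-\frac{f_0'}{f_0}\Big(2\frac{f_1'}{f_1}+\frac{f_2'}{f_2}\Big),\\
R_1&=-\frac{f_2^2}{2f_1^4}-\frac{f_1''}{f_1}-\frac{f_1'}{f_1}\Big(q\frac{f_0'}{f_0}+\frac{f_1'}{f_1}+\frac{f_2'}{f_2}\Big),\\
R_2&=\frac{f_2^2}{2f_1^4}-\frac{f_2''}{f_2}-\frac{f_2'}{f_2}\Big(q\frac{f_0'}{f_0}+2\frac{f_1'}{f_1}\Big).
\end{align*}
Here $f_2^2/f_1^4=\eps^2/U$, $0<f_0'\leq1$, and
$$
\frac{f_0'}{f_0}=\frac{1+\rho^2/2}{\rho\,U},\qquad-\frac{f_0''}{f_0}=\frac{6+\rho^2}{4U^2}\geq\frac1{4U}.
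$$
For $f=U^{-\sigma/2}$ with $\sigma>0$, we have
$$
\frac{f'}f=-\frac{\sigma\rho}U,\qquad\frac{f''}f\leq\frac{\sigma(\sigma+1)}U,\qquad-\frac{f'}f\,\frac{f_0'}{f_0}\geq\frac\sigma{2U}.
$$
Since $\alpha\leq1/4$, $\beta\leq3/2$ and $q\geq18$, it follows that
$$
UR_\rho\geq\frac q4-\frac{35}8,\qquad UR_0\geq\frac14,\qquad
UR_1\geq\alpha\Big(\frac q2-3\Big)-\frac{\eps^2}2\geq\frac{\alpha q}{12},\qquad UR_2\geq\beta\Big(\frac q2-3\Big).
$$
These lower bounds are positive and extend to $\rho=0$ by continuity. Thus $\Ric>0$.

\medskip

\noindent{\bf The upper bound: distances.} We choose
$$
\alpha=\frac1{4(1+\log r)},\qquad\eps^2=\min\Big(1,\frac{\alpha q}2\Big),\qquad m=\eps^{-1/2}.
$$
Then $1\leq m\leq r$ and $m\leq C(1+\frac{\log r}N)^{1/4}$. Define $F(v,s)=\big(0,(mv,m^2s)\big)$. The dilation $(v,s)\mapsto(mv,m^2s)$ is a group homomorphism. The images of two neighbours in $\HH$ are joined, in $\{\rho=0\}$, by a horizontal segment of length $m$. So $F$ is $m$-Lipschitz.

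Let $\gamma\neq\gamma'$ be in $B_r$, write $\gamma^{-1}\gamma'=(v,s)$, and let $\ell=d(F(\gamma),F(\gamma'))\leq2r^2$. By left invariance there is a curve of length $\ell$ from the origin to $F(v,s)$. Along it $U\leq1+\ell^2\leq5r^4$, so that $U^\alpha\leq e$. Its projection on the $(x,y)$-plane has therefore length at most $\sqrt e\,\ell$, and along the curve
$$
\int|\vartheta|\leq\frac\ell\eps\,\sup U^{\alpha+1/2}\leq e\,m^2\,\ell(1+\ell).
$$
Using $ds=\vartheta+\frac12(x\,dy-y\,dx)$, we get
$$
m|v|\leq\sqrt e\,\ell,\qquad m^2|s|\leq e\,m^2\,\ell(1+\ell)+\frac e2\,\ell^2 .
$$
Hence $|v|\leq2\ell$ and $|s|\leq5(\ell+\ell^2)$. A non-trivial element of $\HH$ has $|v|\geq1$ or $|s|\geq1$, so $\ell\geq c$. Consequently
$$
|\gamma^{-1}\gamma'|\leq C\big(|v|+\sqrt{|s|}\big)\leq C\ell .
$$
The distortion of $F$ on $B_r$ is at most $Cm$, which proves Theorem~\ref{theo-main}(ii).~$\rhd$

\end{document}
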